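\documentclass[11pt,a4paper]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=false]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{corollary}[theorem]{\bf Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{\bf Example}

\def\D{\Delta}
\def\C{\mathcal{C}}
\def\m{\mathfrak{m}}
\DeclareMathOperator{\HF}{HF}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\ini}{in}

\begin{document}
\title{A proof of Kalai's conjecture on Cohen-Macaulay flag complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a colored strengthening of the Eisenbud-Green-Harris conjecture for ideals containing a quadratic monomial ideal. It implies Kalai's conjecture that the $f$-vector of a Cohen-Macaulay flag complex is the $f$-vector of a Cohen-Macaulay balanced complex. More generally, every flag complex has the same $f$-vector, Betti numbers, depth and regularity as some balanced shellable complex. We also show that the stronger conjectures of Cook-Nagel and Constantinescu-Varbaro are false.
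\end{abstract}
\maketitle

\section{Introduction}

A conjecture of Kalai, recorded in \cite[p.~100]{St}, compares flag simplicial complexes with balanced ones. A complex is \textit{$r$-colorable} if its vertices can be split into $r$ classes, each meeting every face at most once. It is \textit{balanced} if it is $d$-colorable and of dimension $d-1$. The first part of the conjecture, proved by Frohmader \cite{Fr}, says that every flag complex $\D$ shares its $f$-vector with a balanced complex $\Gamma$. The second part says that $\Gamma$ can be taken Cohen-Macaulay (CM) whenever $\D$ is CM; see also \cite[Conjecture 3.3]{Zh}.

The purpose of this note is to prove the second part (Corollary \ref{kalai}). Browder \cite{Br} obtained its conclusion for certain complexes that are close to being balanced. Caviglia, Constantinescu and Varbaro \cite{CCV} found, for every CM flag complex, a CM balanced complex with the same $h$-vector up to trailing zeros. Their complex has in general a different dimension, and thus a different $f$-vector. In Theorem \ref{general} we also drop the CM hypothesis: for any flag $\D$, one can choose $\Gamma$ shellable, with the same Betti numbers, depth and regularity as $\D$. This sharpens a theorem of Chong and Nevo \cite[Theorem 1.1]{ChN}, who obtained a balanced $\Gamma$ with the same $f$-vector and with top Betti number at least that of $\D$. In the other direction, it was conjectured in \cite{CN} and in \cite[Conjectures 1.4 and 1.5]{CV1} that the $h$-vector of a vertex decomposable, or even CM, flag complex is the $f$-vector of a flag complex. Example \ref{counter} disproves these conjectures with a complex on $11$ vertices.

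The positive results come from a statement on Hilbert functions in $S=K[x_1,\dots,x_n]$, where $K$ is any field. For an ideal containing a regular sequence of $g$ quadrics, the \textit{Eisenbud-Green-Harris conjecture} ({\bf EGH}) \cite{EGH} predicts an ideal with the same Hilbert function containing $x_1^2,\dots,x_g^2$. The main theorem of \cite{CCV} gives such an ideal, with the same projective dimension, for quadratic monomial ideals of height $g$. Abedelfatah \cite{Ab} proved {\bf EGH}, in all degrees, when the regular sequence lies in a subideal generated by products of linear forms. Recent preprints \cite{O1,O2} prove {\bf EGH} and the lex-plus-powers conjecture in characteristic zero. For $h$-vectors of CM flag complexes, however, {\bf EGH} yields only the Kruskal-Katona inequalities, while Kalai's conjecture requires the stronger inequalities of Frankl, F\"uredi and Kalai \cite{FFK}. Theorem \ref{main} supplies them by replacing the $g$ squares with the roughly $g^2/2r+g/2$ generators of
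\[Q_{g,r}=(x_ix_j\ :\ 1\le i\le j\le g,\ \ i\equiv j \bmod r),\]
where $r$ is at most $g$ and, for squarefree ideals, at most the Krull dimension of the quotient.

\section{The result}

Let $I\subseteq S$ be generated by monomials of degree $2$, and let $g$ be its height. We denote by $\nu(I)$ the largest $r$ for which there are variables $a_1,b_1,\dots,a_r,b_r$, with $a_i=b_i$ allowed, such that
\[a_ib_i\in I\ \text{ for all } i,\qquad a_ia_j\notin I\ \text{ and }\ a_ib_j\notin I\ \text{ for all } i<j.\]
For edge ideals this is the ordered matching number of \cite{CV2}. The monomials $a_ib_i$ are pairwise coprime, so $\nu(I)\le g$. Moreover $a_1\cdots a_r$ is a squarefree monomial outside $I$, so $\nu(I)\le\dim S/I$ if $I$ is squarefree.

\begin{theorem}\label{main}
Let $I\subseteq S$ be a nonzero monomial ideal generated in degree $2$, of height $g$, and let $r\ge\nu(I)$. For every proper homogeneous ideal $L\supseteq I$ there exists a monomial ideal $J\subseteq S$ such that $Q_{g,r}\subseteq J$ and
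\[\HF_J=\HF_L,\qquad \pd J=\pd L,\qquad \reg J=\reg L.\]
\end{theorem}

For $r\le g$ the ideal $Q_{g,r}$ has height $g$ and $\nu(Q_{g,r})=r$. So the theorem is sharp: the Hilbert functions of ideals containing some $I$ with given invariants $g$ and $\nu(I)=r$ are exactly those of the ideals containing $Q_{g,r}$.

We first recall the theorem of Frankl, F\"uredi and Kalai. A sequence $c=(c_0,c_1,\dots)$ will be called \textit{$r$-colorable} if some $r$-colorable complex, possibly void, has exactly $c_k$ faces of size $k$ for every $k$. A set of positive integers is \textit{$r$-rainbow} if its elements are pairwise incongruent modulo $r$; only $\emptyset$ is $0$-rainbow. We order the $r$-rainbow sets of each size by letting $F<F'$ if the largest element of their symmetric difference lies in $F'$. Let $\C_r(c)$ consist of the first $c_k$ sets of size $k$, for all $k$. By \cite{FFK}, the sequence $c$ is $r$-colorable if and only if these sets exist and $\C_r(c)$ is a simplicial complex. The latter condition involves only two consecutive sizes at a time. Hence:

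\medskip
\noindent $(*)$ \textit{A sequence $c$ with $c_0\le 1$ is $r$-colorable provided that, for each $k\ge0$, some $r$-colorable complex has exactly $c_{k+1}$ faces of size $k+1$ and at most $c_k$ faces of size $k$.}
\medskip

The heart of the proof is the Artinian case. The argument adapts to quotient rings Frohmader's idea \cite{Fr} of choosing an extremal vertex and coning over its non-neighbors. A related extremal choice of a linear form appears in \cite{Ab}. It is essential for the induction that the statement covers \textit{all} graded quotients.

\begin{proposition}\label{artinian}
Let $I\subseteq S$ be generated by a possibly empty set of monomials of degree $2$, and let $r\ge\nu(I)$. Let $\Theta$ be an ideal generated by linear forms such that $S/(I+\Theta)$ is Artinian. Then $\HF_B$ is $r$-colorable for every graded quotient $B$ of $S/(I+\Theta)$.
\end{proposition}

\begin{proof}
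We use induction on $r$. If $I=0$, which is forced when $r=0$, then $S/\Theta=K$ and there is nothing to prove. So let $I\ne0$. For a variable $x$, let $Z(x)$ be the set of variables $u$ with $xu\in I$. Let $X$ be the set of variables $x$ with $Z(x)\neq\emptyset$.

Take $x\in X$, and let $I'$ be the image of $I$ in the polynomial ring $S/(Z(x))$. Any sequence of pairs $(a_i,b_i)$ as in the definition of $\nu(I')$ can be preceded by $(x,u)$, with $u\in Z(x)$, to give such a sequence for $I$. Thus $\nu(I')\le r-1$. By induction, every graded quotient of
\[B_x=B/(Z(x))B\]
has an $(r-1)$-colorable Hilbert function.

Fix $k\ge0$, and choose $x\in X$ so that $\HF_{B_x}(k)$ is as large as possible. Write $Z(x)=\{u_1,\dots,u_m\}$, and note that each $u_i$ belongs to $X$. Set
\[C_i=B/\bigl((u_1,\dots,u_{i-1})B:_B u_i\bigr),\qquad i=1,\dots,m.\]
Since $(u_1,\dots,u_i)B/(u_1,\dots,u_{i-1})B\cong C_i(-1)$, we have
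\begin{equation}\label{sum}
\HF_B(j)=\HF_{B_x}(j)+\sum_{i=1}^m\HF_{C_i}(j-1)\qquad\text{for all }j.
\end{equation}
The variables in $Z(u_i)$ annihilate $u_i$ in $B$, so $C_i$ is a quotient of $B_{u_i}$. Therefore $\HF_{C_i}$ is $(r-1)$-colorable and, by the choice of $x$,
\begin{equation}\label{max}
\HF_{C_i}(k)\le\HF_{B_{u_i}}(k)\le\HF_{B_x}(k).
\end{equation}

Let $\Sigma_0=\C_{r-1}(\HF_{B_x})$. For $i\ge1$, let $\Sigma_i$ be the complex generated by the faces of size $k$ of $\C_{r-1}(\HF_{C_i})$; it is void if there are none. By \eqref{max}, $\Sigma_i\subseteq\Sigma_0$. Hence, for new vertices $v_1,\dots,v_m$,
\[\Sigma=\Sigma_0\cup\bigcup_{i=1}^m\{F\cup\{v_i\}\ :\ F\in\Sigma_i\}\]
is a simplicial complex. It is $r$-colorable, because all the $v_i$ can receive the same new color. By \eqref{sum}, it has exactly $\HF_B(k+1)$ faces of size $k+1$ and at most $\HF_B(k)$ faces of size $k$. We conclude by $(*)$.
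\end{proof}

To pass to positive dimension we need some standard facts. Write $y_j=x_{n+1-j}$. For a monomial ideal $M$, put
\[M^{(0)}=M,\qquad M^{(j)}=M:y_j^\infty\quad(1\le j\le n),\qquad M^{(n+1)}=S.\]
One says that $M$ is of \textit{Borel type} if these ideals form an increasing chain \cite{HPV}. In this case, call \textit{roots of level $j$} the monomials of $M^{(j+1)}\setminus M^{(j)}$ that are not divisible by any of $y_1,\dots,y_j$. The ideals $M^{(j)}$ and $M^{(j+1)}$ are both saturated with respect to each of $y_1,\dots,y_j$, and their quotient is killed by a power of every other variable. So $M^{(j+1)}/M^{(j)}$ is a finite free $K[y_1,\dots,y_j]$-module, with the roots of level $j$ as a basis. In particular, each monomial outside $M$ can be written in exactly one way as a root, of some level $j$, times a monomial in $y_1,\dots,y_j$. We set $p_j^M(z)=\sum z^{\deg u}$, where $u$ runs over the roots of level $j$.

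Suppose that a nonzero graded module $N$ has an increasing filtration whose $j$-th quotient is zero or CM of dimension $j$, with Hilbert series $p_j(z)/(1-z)^j$. Then $N$ is called \textit{sequentially CM}. The long exact sequences identify $H^j_\m(N)$ with $H^j_\m$ of the $j$-th quotient. Its Hilbert series is therefore $p_j(z)/(z-1)^j$, expanded in powers of $1/z$, and
\begin{equation}\label{seq}
\sum_k\HF_N(k)z^k=\sum_j\frac{p_j(z)}{(1-z)^j},\quad \depth N=\min\{j:p_j\ne0\},\quad \reg N=\max_j\deg p_j.
\end{equation}
This applies to $N=S/M$ and $p_j=p_j^M$ when $M$ is of Borel type.

\begin{proof}[Proof of Theorem \ref{main}]
All the invariants involved are preserved by field extension, so let $K$ be infinite. Put $e=n-g$ and $P=K[x_1,\dots,x_g]$, so that $S=P[y_1,\dots,y_e]$. We will modify an ideal one $y$-degree at a time, as in \cite{CK}.

Let $\varphi$ be a general linear change of coordinates. Then $S/(\varphi I+(y_1,\dots,y_e))$ is Artinian, and $G=\ini(\varphi L)$ is the generic initial ideal of $L$ for the reverse lexicographic order. By results of Bayer and Stillman, $G$ is of Borel type and has the same projective dimension and regularity as $L$ \cite[15.20, 15.24, 19.11, 20.21]{Ei}. Write $G=\bigoplus_{a\in\mathbb N^e}G_ay^a$, where each $G_a$ is a monomial ideal of $P$.

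We claim that $\HF_{P/G_a}$ is $r$-colorable. Expand each $f\in S$ as $\sum_b f_by^b$ with $f_b\in P$. Let $L_a$ be the ideal of $P$ spanned by the $f_a$, where $f\in\varphi L$ is homogeneous and $f_b=0$ for all $b$ lexicographically smaller than $a$. For such an $f$ with $f_a\neq0$ we have $\ini(f)=\ini(f_a)y^a$, and it follows that $\ini(L_a)=G_a$. Multiplication by $y^a$ shows that $L_0\subseteq L_a$, and $P/L_0=S/(\varphi L+(y_1,\dots,y_e))$. Thus $P/L_a$ is isomorphic to a graded quotient of $S/(I+\Theta)$, with $\Theta=\varphi^{-1}(y_1,\dots,y_e)$. The claim follows from Proposition \ref{artinian}.

Since $\HF_{P/G_a}(1)\le g$, the vertices of the complex $\C_r(\HF_{P/G_a})$ lie in $[g]=\{1,\dots,g\}$. Let $J_a\subseteq P$ be the monomial ideal whose standard monomials are the products $x_F=\prod_{i\in F}x_i$, for $F$ in this complex. Then $J_a$ contains the generators of $Q_{g,r}$ and has the same Hilbert function as $G_a$. As initial segments are nested,
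\begin{equation}\label{nested}
G_a\subseteq G_b\ \Longrightarrow\ J_a\subseteq J_b.
\end{equation}
Hence $J=\bigoplus_aJ_ay^a$ is a monomial ideal containing $Q_{g,r}$, and $\HF_J=\HF_G=\HF_L$.

Finally, let $\varepsilon_1,\dots,\varepsilon_e$ be the unit vectors of $\mathbb N^e$. For $1\le j\le e$, the $y^a$-components of $G^{(j)}$ and $J^{(j)}$ are $G_{a+s\varepsilon_j}$ and $J_{a+s\varepsilon_j}$, with $s\gg0$. For $j>e$ we have $G^{(j)}=J^{(j)}=S$. So $J$ is of Borel type by \eqref{nested}, and $G^{(j)}$ and $J^{(j)}$ have the same Hilbert function for all $j$. This gives
\begin{equation}\label{same}
p_j^J=p_j^G\qquad\text{for all }j.
\end{equation}
By \eqref{seq} and the Auslander-Buchsbaum formula, $J$ and $G$ have the same projective dimension and the same regularity.
\end{proof}

One cannot ask in addition that $J$ be generated in degree $2$, even when $L=I$ is the Stanley-Reisner ideal $I_\D$ of a CM flag complex. Such a $J$ would be unmixed, hence extended from $K[x_1,\dots,x_g]$, and $h(\D)$ would be the $f$-vector of a flag complex. The next example rules this out, and disproves the conjectures of \cite{CN,CV1} mentioned in the introduction.

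\begin{example}\label{counter}
Let $k\ge3$, and consider the three color classes $\{a,b,c\}$, $\{u_0,\dots,u_k\}$ and $\{v_0,\dots,v_k\}$. Let $\D$ be the balanced flag complex whose non-edges are the pairs inside a class, together with
\[au_1,\qquad av_1,\qquad bu_i\ \text{ and }\ cv_i\quad(2\le i\le k).\]

We check that $\D$ is pure and vertex decomposable. Each $u_i$ and each $v_j$ is non-adjacent to at most one of $a,b,c$, while $u_0$ and $v_0$ are adjacent to all vertices of the other colors. So every induced subcomplex containing $a,b,c,u_0,v_0$ is pure of dimension $2$. Delete the vertices $u_k,\dots,u_1,v_k,\dots,v_1$ in this order. Each is a shedding vertex at its turn, because it can be replaced by $u_0$ or $v_0$ in any face. Its link is a connected graph, hence vertex decomposable. What remains at the end is a double cone over three points, which is vertex decomposable too.

The vertices $a,b,c$ lie in $k^2$, $2k+2$ and $2k+2$ triangles respectively. We find
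\[f(\D)=\bigl(1,\ 2k+5,\ k^2+6k+7,\ (k+2)^2\bigr),\qquad h(\D)=(1,\ 2k+2,\ k^2+2k,\ 1).\]
Now consider a graph with $2k+2$ vertices and exactly one triangle. Each of the other $2k-1$ vertices has at most one neighbor in the triangle, and by Mantel's theorem these vertices span at most $k^2-k$ edges. The number of edges is thus at most
\[3+(2k-1)+(k^2-k)=k^2+k+2<k^2+2k.\]
So $h(\D)$ is not the $f$-vector of a flag complex. For $k=3$ we get $h(\D)=(1,8,15,1)$.
\end{example}

We now deduce Kalai's conjecture.

\begin{corollary}\label{kalai}
Let $\D$ be a $(d-1)$-dimensional flag complex which is CM over some field. Then $h(\D)$ is the $f$-vector of a $d$-colorable complex, and there exists a pure shellable, hence CM, balanced complex $\Gamma$ with $f(\Gamma)=f(\D)$.
\end{corollary}

\begin{proof}
We may take the field infinite. Then $h(\D)$ is the Hilbert function of the quotient of $K[\D]$ by a linear system of parameters. Since $\nu(I_\D)\le d$, Proposition \ref{artinian} gives a $d$-colorable complex $\Sigma$ with $f(\Sigma)=h(\D)$.

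The rest is a construction of Bj\"orner, Frankl and Stanley \cite{BFS}. Add a new vertex $w_c$ of color $c$ for each $c\in[d]$. For $R\in\Sigma$, let $F_R$ be the union of $R$ and the $w_c$ whose colors do not occur in $R$. The $F_R$ are the facets of a balanced complex $\Gamma$ of dimension $d-1$. Listing them by increasing $|R|$ gives a shelling in which the unique minimal new face of $F_R$ is $R$. Hence $h(\Gamma)=f(\Sigma)=h(\D)$. As the dimensions agree, $f(\Gamma)=f(\D)$.
\end{proof}

We do not know whether $d$ can always be lowered to the degree of the $h$-polynomial in the first assertion, or whether $\nu(I)$ can be replaced by $\reg S/I$ in Theorem \ref{main}.

\section{The non-Cohen-Macaulay case}

In this section complexes need not be pure, and shellability is meant in the sense of Bj\"orner and Wachs \cite{BW}.

\begin{theorem}\label{general}
For every flag complex $\D$ and every field $K$ there exists a balanced shellable complex $\Gamma$ such that $f(\Gamma)=f(\D)$,
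\[\depth K[\Gamma]=\depth K[\D],\qquad \reg K[\Gamma]=\reg K[\D],\]
and $\dim_K\widetilde H_i(\Gamma;K)=\dim_K\widetilde H_i(\D;K)$ for all $i$.
\end{theorem}

\begin{proof}
We may assume that $K$ is infinite and that $\D$ is not a simplex. Let $\D$ have $n$ vertices and dimension $d-1$. Apply the proof of Theorem \ref{main} to $L=I=I_\D$, with $r=e=d$ and $g=n-d$, and keep its notation. Write $p_j$ for the polynomials in \eqref{same}; they vanish for $j>d$. The formulas \eqref{seq} then give the Hilbert series, depth and regularity of $K[\D]$. We will turn $J$ into a complex by a colored version of the squarefree operation of symmetric algebraic shifting \cite{Ka}.

\smallskip
\noindent\textit{Step 1: $\deg p_j\le j$, and the coefficient of $z^j$ in $p_j$ is $\dim_K\widetilde H_{j-1}(\D;K)$.}

Let $A_j=S/(\varphi I+(y_1,\dots,y_j))$ for $0\le j\le d$. Since $\varphi$ is general, $y_{j+1}$ has an annihilator of finite length in $A_j$. For $j<d$ and $i\ge0$ this gives exact sequences
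\[H^i_\m(A_j)_k\to H^i_\m(A_{j+1})_k\to H^{i+1}_\m(A_j)_{k-1}\to H^{i+1}_\m(A_j)_k.\]
By Hochster's formula \cite[Theorem 5.3.8]{BH}, $H^i_\m(A_0)$ vanishes in positive degrees and its degree $0$ part is $\widetilde H^{i-1}(\D;K)$. Induction on $j$ shows that $H^i_\m(A_j)_k=0$ for $k>j$, and that $H^i_\m(A_j)_j\cong\widetilde H^{i+j-1}(\D;K)$.

Now $H^0_\m(A_j)=0:_{A_j}y_{j+1}^\infty$. Taking reverse lexicographic initial ideals commutes with adding the last variable and with colons by it \cite[Proposition 15.12]{Ei}. So the Hilbert function of $H^0_\m(A_j)$ counts the monomials of $G^{(j+1)}\setminus G$ that are not divisible by any of $y_1,\dots,y_j$. These are all the roots of $G$ of level $j$, together with some roots of lower level. Thus roots of level $j$ have degree at most $j$, for every $j$. In particular the roots of lower level do not contribute in degree $j$, and the assertion follows.

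\smallskip
\noindent\textit{Step 2: passing to strongly stable ideals.}

For a $d$-rainbow set $R\subseteq[g]$, let $M_R\subseteq\mathbb Q[y_d,\dots,y_1]$ be generated by the monomials $m$ with $x_Rm\in J$. These ideals are of Borel type, and they increase with $R$. Since $Q_{g,d}\subseteq J$, the roots of $J$ of level $j$ are exactly the monomials $x_Ru$, with $u$ a root of $M_R$ of level $j$.

Let $N_R$ be the reverse lexicographic generic initial ideal of $M_R$ over $\mathbb Q$, with $y_d>\dots>y_1$. (This change of characteristic is borrowed from \cite{CS}.) The $N_R$ are strongly stable and increase with $R$. Therefore:

\medskip
\noindent $(**)$ \textit{If $m\notin N_R$ and $R'\subseteq R$, and if $m'$ arises from the monomial $m$ by deleting factors and lowering indices, then $m'\notin N_{R'}$.}
\medskip

By a theorem of Herzog and Sbarra \cite[Theorem 3.1]{HS}, passing to the generic initial ideal preserves the Hilbert functions of the local cohomology modules of a sequentially CM quotient. Hence $p_j^{N_R}=p_j^{M_R}$, and
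\begin{equation}\label{roots}
p_j(z)=\sum_Rz^{|R|}p_j^{N_R}(z).
\end{equation}
By Step 1, every root $u$ of $N_R$ of level $j$ satisfies $|R|+\deg u\le j$.

\smallskip
\noindent\textit{Step 3: the complex $\Gamma$.}

Color each $i\in[g]$ by its residue modulo $d$, taken in $[d]$, and add a new vertex $w_c$ of color $c$ for each $c\in[d]$. Let $F$ be a set of vertices with distinct colors. Denote by $\mu(F,c)$ the number of colors greater than $c$ that do not occur in $F$, and put
\[m(F)=\prod_{w_c\in F}y_{d-\mu(F,c)}.\]
Let $\Gamma$ be the family of all such $F$ with $m(F)\notin N_{F\cap[g]}$. Removing a vertex from $F$ deletes at most one factor of $m(F)$ and can only lower the indices of the others. So $\Gamma$ is a $d$-colorable simplicial complex by $(**)$.

Fix $R$, let $\rho=|R|$, and let $c(1)<\dots<c(d-\rho)$ be the colors not occurring in $R$. If $F=R\cup\{w_{c(t_1)},w_{c(t_2)},\dots\}$ with $t_1>t_2>\cdots$, then
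\begin{equation}\label{indices}
m(F)=y_{i_1}y_{i_2}\cdots,\qquad\text{where }\ i_l=t_l+\rho+l-1\ \text{ and }\ i_1\ge i_2\ge\cdots.
\end{equation}
Conversely, let $u=y_{i_1}\cdots y_{i_q}$ be a root of $N_R$ of level $j$, with $i_1\ge\dots\ge i_q$. All its indices exceed $j$, and $j\ge\rho+q$. So the numbers $t_l=i_l-\rho-l+1$ satisfy $d-\rho\ge t_1>\dots>t_q>j-\rho-q$. Put
\[F_0=R\cup\{w_{c(t_1)},\dots,w_{c(t_q)}\},\qquad F_1=F_0\cup\{w_{c(1)},\dots,w_{c(j-\rho-q)}\}.\]
Let $F$ have distinct colors and $F\cap[g]=R$. By \eqref{indices}, $m(F)$ is $u$ times a monomial in $y_1,\dots,y_j$ if and only if $F_0\subseteq F\subseteq F_1$. Consequently $\Gamma$ is the disjoint union of the intervals $[F_0,F_1]$, one for each pair $(R,u)$, and
\[|F_0|=|R|+\deg u,\qquad |F_1|=j.\]
By \eqref{roots}, $p_j(z)$ is the sum of $z^{|F_0|}$ over the intervals with $|F_1|=j$.

\smallskip
\noindent\textit{Step 4: the intervals form a shelling.}

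Give $w_c$ weight $c$, and give the vertices in $[g]$ weight $d+1$. Order the intervals by decreasing $|F_1|$ and, for equal size, by increasing total weight of $F_1$, breaking ties arbitrarily. Let $[F_0,F_1]$ be an interval with $|F_1|=j$, and let $v\in F_0$. We claim that the interval $[F_0',F_1']$ containing $F=F_1\setminus\{v\}$ comes earlier.

We have $m(F_1)y_j^s\notin N_{F_1\cap[g]}$ for all $s$. By $(**)$, also $m(F)y_j^s\notin N_{F\cap[g]}$ for all $s$. So the root of $m(F)$ has level at least $j$, that is, $|F_1'|\ge j$. If the inequality is strict we are done. Otherwise $F_1'=F\cup\{w_c\}$ for some $w_c\in F_1'\setminus F_0'$. By the construction of the intervals, all colors smaller than $c$ occur in $F_1'$, hence in $F$. Thus the color of $v$ is at least $c$. Moreover $v\ne w_c$, since the two intervals are different and therefore disjoint. So $v$ is heavier than $w_c$, which proves the claim.

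By induction, the union of any initial segment of intervals is a subcomplex. Since the sizes $|F_1|$ weakly decrease, the sets $F_1$ are the facets of $\Gamma$. They are listed in a shelling order, with minimal new faces $F_0$.

\smallskip
The shelling gives an increasing filtration of $K[\Gamma]$, starting from the last facet, whose quotients are the polynomial rings on the sets $F_1$, shifted to start in degree $|F_0|$. Their dimensions weakly increase. Grouping them by dimension, we see that $K[\Gamma]$ is sequentially CM with the polynomials $p_j$. By \eqref{seq} it has the same Hilbert series, depth and regularity as $K[\D]$. In particular $f(\Gamma)=f(\D)$, so $\Gamma$ has dimension $d-1$ and is balanced. Finally, $\dim_K\widetilde H_{j-1}(\Gamma;K)$ is the number of intervals with $|F_0|=|F_1|=j$ \cite[Theorem 4.1]{BW}. This is the coefficient of $z^j$ in $p_j$, which equals $\dim_K\widetilde H_{j-1}(\D;K)$ by Step 1.
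\end{proof}

\end{document}
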